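\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\diam}{\mathrm{diam}\,}

\begin{document}

\title{\large\textbf{GENERIC REGULARITY OF ISOPERIMETRIC REGIONS\\ UP TO DIMENSION ELEVEN}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
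\noindent On a closed manifold of dimension at most eleven, we prove that all isoperimetric regions have smooth nondegenerate boundary for an open and dense set of metrics and enclosed volumes. The same holds at each fixed volume, and at almost every volume for a generic metric. Generic smoothness was previously known up to dimension eight. In higher dimensions we show that the singular set generically has codimension greater than ten in the boundary.
\end{abstract}

\tableofcontents

\section{Introduction}

An isoperimetric region in a closed Riemannian manifold $(M^{n+1},g)$ has the least perimeter among all sets of its volume. Its boundary is a smooth hypersurface of constant mean curvature outside a closed set of dimension at most $n-7$ \cite{GMT83,Mo03}, and singularities do occur in every dimension $n+1\geq 8$ \cite{N24,MN26}. Marshall-Stevens, Niu and Parise \cite{MNP25} proved that in dimension eight they are absent for a Baire generic metric and enclosed volume. In higher dimensions, where singular points need not be isolated, the question has remained open; see \cite{N26}. We settle it in dimensions nine, ten and eleven.

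\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $2\leq n+1\leq 11$. For a smooth metric $g$ and $0<t<\Vol_g(M)$, call $(g,t)$ good if every isoperimetric region of volume $t$ in $(M,g)$ has smooth nondegenerate boundary.
\begin{enumerate}
\item The good pairs form an open and dense set.
\item For each $t>0$, the metrics $g$ for which $(g,t)$ is good are open and dense among those with $\Vol_g(M)>t$.
\item For a generic metric $g$, the volumes $t$ for which $(g,t)$ is not good form a relatively closed subset of $(0,\Vol_g(M))$ of Lebesgue measure zero.
\end{enumerate}
All three statements also hold within each conformal class.
\end{theorem}

Spaces of metrics carry the $C^\infty$ topology, and \textit{generic} refers to a countable intersection of open dense sets. Part 3 is not contained in \cite{MNP25} even in dimension eight. By \cite[Remark 1]{MNP25}, it cannot hold for every metric. In the remaining dimensions we lower the bound $n-7$ by more than three.

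\begin{theorem}\label{thm:high}
There is an absolute constant $\varepsilon>0$ with the following property. Let $M$ be a closed connected manifold of dimension $n+1\geq 12$. The boundary of every isoperimetric region of volume $t$ in $(M,g)$ has a singular set of Hausdorff dimension at most $n-10-\varepsilon$
\begin{enumerate}
\item for a generic pair $(g,t)$;
\item for each $t>0$ and a generic metric $g$ with $\Vol_g(M)>t$;
\item for a generic metric $g$ and almost every $t$.
\end{enumerate}
All three statements also hold within each conformal class.
\end{theorem}

\begin{remark}
One would like Theorem \ref{thm:main} in all dimensions. We do not prove this, and the corresponding statement for area-minimising hypersurfaces is also open from dimension twelve on. The restriction enters only through Theorem \ref{thm:family} below. Our reduction of the isoperimetric problem to that theorem is valid in every dimension.
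\end{remark}

By Niu's generic uniqueness theorem \cite{N26}, a generic pair in dimension at most eleven therefore has exactly one isoperimetric region, which is smooth and strictly stable. The deduction of \cite[Corollary 1]{MNP25} from \cite{CES23} also applies, and carries the generic quadratic quantitative isoperimetric inequality to these dimensions.

\bigskip

For area minimisers, generic regularity in dimension eight is due to Hardt--Simon \cite{HS85} and Smale \cite{Sm93}. Chodosh, Mantoulidis and Schulze \cite{CMS23,CMS24} reached dimension ten. Together with Wang \cite{CMSW25} they reached dimension eleven, and obtained a bound of the form $n-10-\varepsilon_n$ beyond it. Theorems \ref{thm:main} and \ref{thm:high} thus give the isoperimetric problem the same range as the area-minimising one. These works study one-parameter families of disjoint minimisers, which are produced by cutting and pasting. That operation does not respect a volume constraint, and isoperimetric boundaries may cross.

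Isolated singularities of constant mean curvature hypersurfaces are smoothed locally in \cite{BL24,BM23}, but the resulting hypersurfaces are not known to be isoperimetric. The proof in \cite{MNP25} follows instead the approach of Li--Wang \cite{LW25}, which relies on the singular points being isolated.

\subsection{Strategy}

Our main observation is that the isoperimetric regions near a given one, $\Omega_0$, can still be sorted into nested families. We show (in Proposition \ref{prop:growth}) that each of them minimises an \textit{unconstrained} functional $\Per(E)-\int_E h$, where $h$ is constant near the singular set of $\partial\Omega_0$. Penalising a critical point to make it a minimiser is an idea used in \cite{Wh94}, and testing only against minimisers of auxiliary problems is the selection principle of \cite{CL12}. The difficulty here is that the penalty has to vanish near the singular set. We overcome it by proving (in Proposition \ref{prop:nonconc}) that the volume between two nested boundaries does not concentrate on the singular set, whatever its structure. This rests on the Harnack inequality of \cite{BG72}, in the spirit of \cite{S87,W24}.

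\bigskip

We then vary the volume, and vary the metric in a finite-dimensional conformal family. We use the mean curvature, together with finitely many values of $h$, as coordinates on the resulting set of isoperimetric regions. The metric and volume are Lipschitz functions of these coordinates. When only the first coordinate moves, $h$ changes monotonically, so the regions are nested (Proposition \ref{prop:null}). By Fubini's theorem it remains to show that almost every member of a nested family is regular.

\bigskip

This is Theorem \ref{thm:family}, a prescribed mean curvature version of \cite[Corollary 1.5]{CMSW25}. That result concerns area-minimising boundaries in a fixed smooth metric and cannot be applied here, so we give a full proof. Cone splitting and superlinear separation of leaves come from \cite{CMS23,CMS24}, which build on \cite{S08}, and the final covering argument is of the type in \cite{FRS20}. The dichotomy needed in dimension eleven, between fast decay and a smaller effective spine, is that of \cite{CMSW25}. We obtain it from a maximum principle, as in the non-concentration estimates of \cite{Sz20}, using an explicit function from \cite{L17}. A nonzero mean curvature is then a harmless error term.

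\subsection{Structure}

Section \ref{sec:pairs} fixes notation and proves the non-concentration of volume. Section \ref{sec:families} treats nested families. Section \ref{sec:iso} arranges isoperimetric regions into such families, and Section \ref{sec:proof} proves Theorems \ref{thm:main} and \ref{thm:high}. Appendix \ref{sec:cones} contains the estimates on minimising cones used in Section \ref{sec:families}.

\section{Notation, almost minimisers, and ordered pairs}\label{sec:pairs}

\subsection{Notation}

\begin{itemize}
\item $M$ is closed and connected, of dimension $n+1$. We write $\mathcal G$ for the space of smooth metrics, and $\mathcal P$ for the pairs $(g,t)$ with $0<t<\Vol_g(M)$. We write $\mathcal T$ for the \textbf{triples} $(g,t,\Omega)$ in which $\Omega$ is an isoperimetric region for $(g,t)\in\mathcal P$. Sets carry the $L^1$ topology, and $\Pi:\mathcal T\to\mathcal P$ is the projection. Subsequences are not relabelled.

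\item For a Caccioppoli set $E$, the boundary $\partial E$ is the support of the perimeter measure. Its regular part is $\Sigma$, and $\Sing(\Sigma)=\partial E\setminus\Sigma$. The outward normal is $\nu$, the mean curvature is $\mathrm{div}_\Sigma\nu$, and $L_\Sigma=\Delta+|\mathrm{I\!I}|^2+\mathrm{Ric}(\nu,\nu)$. A smooth closed $\Sigma$ is \textbf{nondegenerate} if $u=0$ is the only function with $\int_\Sigma u=0$ and $L_\Sigma u$ constant. The density ratios and density of $\partial E$ are $\Theta(x,s)$ and $\Theta(x)$.

\item $B_s(Z)$ is the open $s$-neighbourhood of a point or set $Z$, and $\B_s(x)$ is a Euclidean ball, with $\B_s=\B_s(0)$. \textbf{Rescaling at $(x,\rho)$} means pulling back by $v\mapsto\exp_x(\rho v)$ and multiplying the metric by $\rho^{-2}$.

\item A nonflat minimising hypercone is written $\C=\C_0\times\R^k$ with $k$ maximal. The factor $\R^k$ is its \textbf{spine}, and $m=n-k\geq7$. We use coordinates $(z,y)\in\R^{m+1}\times\R^k$ and put $r=|z|$. Let $\mu_1$ be the bottom of the Dirichlet spectrum of $-(\Delta+|\mathrm{I\!I}|^2)$ on the regular part of the link of $\C_0$. Stability gives $-\mu_1\leq(m-2)^2/4$. We let $\alpha(\C)$ be the smaller root of $\alpha(m-2-\alpha)=-\mu_1$.

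\item $\Q$ is the set of rotations of $\C_{p,q}\times\R^{n-7}$, for $(p,q)=(3,3)$ or $(2,4)$, where
\[\C_{p,q}=\{(a,b)\in\R^{p+1}\times\R^{q+1} : q|a|^2=p|b|^2\}.\]
For $\C\in\Q$ let $d_\C\leq r$ be the distance to $\C$. The \textbf{excess} of a set $S$ in a ball $B$ is
\[D(S,\C;B)=\sup_{S\cap B}r^3d_\C.\]
For a translate of $\C$, we measure $r$ from the translated spine.
\end{itemize}

\subsection{Preliminaries}

A set $E$ is a \textbf{$\Lambda$-almost minimiser} if $\Per_g(E;B_s(x))\leq\Per_g(F;B_s(x))+\Lambda s^{n+1}$ whenever $s\leq1/\Lambda$ and $E\Delta F\Subset B_s(x)$. We write $(E,h)\in\M(g,\Lambda)$ if, in addition, $\|h\|_{C^{0,1}(M)}\leq\Lambda$ and $\Sigma$ has mean curvature $h$. We use the following known facts.

\begin{enumerate}[(F1)]
\item \cite{T82,M12,S83} For $\Lambda$-almost minimisers, $\Sigma$ is $C^{1,1/2}$ and $\dim\Sing(\Sigma)\leq n-7$. The density ratios are bounded above and below. A point with a tangent cone contained in a half-space is regular. The class is compact as the metric converges. Convergence in $L^1$ implies convergence of the boundaries as varifolds, in Hausdorff distance, and as single $C^1$ graphs near regular points of the limit. Limits of rescalings at $(x_j,\rho_j)$ with $\rho_j\to0$ minimise perimeter in $\R^{n+1}$. In $\M(g,\Lambda)$ the graphs are locally bounded in $C^{2,1/2}$, and the monotonicity formula holds.

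\item \cite{BG72,S87} Let $E$ minimise perimeter in $\R^{n+1}$, with $0\in\partial E$. Then $\Sigma$ is connected, and every superharmonic $w\geq0$ on $\Sigma$ satisfies
\[s^{-n}\int_{\Sigma\cap\B_s}w\leq C(n)\inf_{\Sigma\cap\B_s}w.\]
If $F$ is another minimiser, nested with $E$, and $\partial E\cap\partial F\neq\emptyset$, then $E=F$.

\item \cite{Z18} For a nonflat minimising cone, $\mu_1\leq-(m-1)$, with equality only if the link of $\C_0$ is a product of two spheres. In $\R^8$ the minimising cones of this form are $\C_{3,3}$ and $\C_{2,4}$ (see \cite[Section 1]{L17}).

\item \cite{GMT83,Mo03}, \cite[Example 21.3]{M12}, \cite[Lemma 1]{MNP25} The map $\Pi$ is proper. Each triple has a neighbourhood and a constant $\Lambda_0$ such that, throughout that neighbourhood,
\[\Per_g(\Omega)\leq\Per_g(F)+\Lambda_0\Vol_g(F\Delta\Omega)\quad\text{for all }F.\]
The regular part of $\partial\Omega$ has constant mean curvature $H$. Convergence in $\mathcal T$ is smooth near regular points of the limit.
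\end{enumerate}

By (F3), $\alpha(\C)>1$ always, and $\alpha(\C)\geq3-\sqrt2$ if $m=8$. If $m=7$ then $\alpha(\C)\geq2$, with equality exactly on $\Q$. The links of nonflat minimising cones in $\R^8$ are smooth and form a smoothly compact family. Those of $\C_{3,3}$ and $\C_{2,4}$ are isolated in this family up to rotation, because all their Jacobi fields come from rotations. So there is an absolute constant $\varepsilon\in(0,1/3]$ such that $\alpha(\C)\geq2+\varepsilon$ when $m=7$ and $\C\notin\Q$. Considering $m=7$, $m=8$ and $m\geq9$ in turn, we get
\begin{equation}\label{eq:gap}
k-1-\alpha(\C)\leq n-10-\varepsilon\qquad\text{for all }\C\notin\Q.
\end{equation}

\subsection{Non-concentration of volume}

\begin{definition}
Two elements $(E,h),(F,h')\in\M(g,\Lambda)$ form an \textbf{ordered pair} with gap $\delta>0$ if $E\subset F$ and $\delta\leq h'-h\leq3\delta$ on $M$.
\end{definition}

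Suppose that the two boundaries are graphs, bounded in $C^{2,1/2}$, over a connected domain. The difference $w\geq0$ of the graph functions solves a uniformly elliptic equation
\[a^{il}w_{il}+b^iw_i+cw=-f,\qquad \delta\leq f\leq3\delta,\]
whose coefficients are bounded, with $a^{il}$ H\"older continuous. Comparison with a paraboloid on small balls gives $w\geq c'\delta$ locally. The Harnack inequality and the $W^{2,p}$ estimates \cite[Chapter 9]{GT01} then give, on compact subsets and for each $p<\infty$,
\begin{equation}\label{eq:harnack}
\delta+\|w\|_{C^1}+\|w\|_{W^{2,p}}\leq C\inf w.
\end{equation}

Consider ordered pairs $E_j\subset F_j$ in $\M(g_j,\Lambda)$, with $g_j\to g$. We say that the sequence \textbf{collapses} to $E$ if either $E_j$ and $F_j$ both converge to $E$ in $M$, or their rescalings at some $(x_j,\rho_j)$, $\rho_j\to0$, both converge to $E\subset\R^{n+1}$. In the second case we work with the rescaled objects.

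Let $w_j$ be the difference of the graph functions over an exhaustion of the regular part $\Sigma$ of $\partial E$. If $a_j>0$ and $w_j/a_j$ is locally bounded, then by \eqref{eq:harnack} it subconverges in $C^1_{\rm loc}$ to some $w\geq0$. In the rescaled case the coefficients of the equation tend to those of $L_\Sigma$. Hence $L_\Sigma w\leq0$, and $w$ is integrable on bounded sets by (F2).

\begin{proposition}[Non-concentration]\label{prop:nonconc}
Suppose that a sequence of ordered pairs collapses to $E$, and that $w_j/a_j\to w$ locally uniformly on $\Sigma$, where $w$ is integrable on bounded sets. Then the measures $a_j^{-1}\mathbf 1_{F_j\setminus E_j}\,d\Vol$ converge weakly to $w\,d\mathcal H^n|_\Sigma$.
\end{proposition}

\begin{proof}
For $x\in\partial E_j$ put $v_j(x,s)=\Vol((F_j\setminus E_j)\cap B_s(x))$. Let $m_j(x,s)$ be the least median, with respect to area, of the function $\mathrm{dist}(\cdot,\partial F_j)$ on $\partial E_j\cap B_s(x)$.

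\textit{Step 1.} Assume that for some numbers $\Gamma_j$ and $s_0>0$,
\begin{equation}\label{eq:assume}
v_j(x,s)\leq\Gamma_j\,(m_j(x,s)+a_j)\,s^n\qquad\text{for all }x\in\partial E_j,\ s\leq s_0.
\end{equation}
We claim that for compact $Z\subset\Sing(\Sigma)$ and small $\theta$,
\begin{equation}\label{eq:cover}
\limsup_{j\to\infty}\frac{\Vol((F_j\setminus E_j)\cap B_\theta(Z))}{\Gamma_ja_j}\leq C\int_{\Sigma\cap B_{4\theta}(Z)}(w+1),
\end{equation}
with $C$ independent of $\theta$. Take a maximal $\theta$-separated set $\{x^i\}\subset Z$ and points $x^i_j\in\partial E_j$ tending to $x^i$. For large $j$ the balls $B_{3\theta}(x^i_j)$ cover $B_\theta(Z)$. In each of them, all but a fraction $o(1)$ of $\partial E_j$ is graphical over $\Sigma$. Chebyshev's inequality therefore gives
\[\limsup_{j\to\infty}\frac{m_j(x_j^i,3\theta)}{a_j}\leq C\theta^{-n}\int_{\Sigma\cap B_{4\theta}(x^i)}w.\]
Summing \eqref{eq:assume} over $i$ and using bounded overlap proves \eqref{eq:cover}. The right side of \eqref{eq:cover} tends to zero with $\theta$.

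\textit{Step 2.} We claim that for any sequence of ordered pairs with $g_j\to g$ there is a $\Gamma$ such that, before any rescaling,
\begin{equation}\label{eq:weakharnack}
v_j(x,s)\leq\Gamma m_j(x,s)s^n\qquad\text{for all }j\geq\Gamma,\ x\in\partial E_j,\ s\leq1/\Gamma.
\end{equation}
If not, then along a subsequence there are $\sigma_j>0$ for which the finite numbers
\[\Gamma_j=\sup_{x\in\partial E_j,\ s\leq1/j}\frac{v_j(x,s)}{(m_j(x,s)+\sigma_j)s^n}\]
tend to infinity. Rescale at a pair $(x_j,\rho_j)$ where the quotient exceeds $\Gamma_j/2$, and set $a_j=m_j(0,1)+\sigma_j/\rho_j$. Then \eqref{eq:assume} holds with $s_0=1$, and $v_j(0,1)\geq\Gamma_ja_j/2$.

In particular $a_j\to0$. The limits of $E_j$ and $F_j$ thus share a boundary point, and coincide by (F2). Apply \eqref{eq:harnack} on a connected compact subset of $\Sigma$ containing most of the area of $\Sigma\cap\B_1$. This shows that $w_j/a_j$ is locally bounded, so it subconverges to a function $w$ which is integrable on bounded sets.

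Now use \eqref{eq:cover} with $Z=\Sing(\Sigma)\cap\overline{\B}_1$, fixing $\theta$ so that the right side is less than $1/4$. Outside $B_\theta(Z)$ the boundaries are graphs. Hence $v_j(0,1)\leq\Gamma_ja_j/4+C_\theta a_j$ for large $j$, a contradiction.

\textit{Step 3.} Inequality \eqref{eq:weakharnack} is scale invariant, so \eqref{eq:cover} holds with $\Gamma_j=\Gamma$. No mass therefore accumulates on $\Sing(\Sigma)$. Away from it, the conclusion follows from graphical convergence.
\end{proof}

\begin{corollary}\label{cor:quarter}
Given $(g_0,t_0,\Omega_0)\in\mathcal T$ and $\Lambda$, there is $\rho_0>0$ such that
\[\Vol_g\big((F\setminus E)\cap B_{\rho_0}(\Sing(\Sigma_0))\big)\leq\tfrac14\Vol_g(F\setminus E)\]
for every ordered pair $E\subset F$ in $\M(g,\Lambda)$ with $g$ close enough to $g_0$ and with $E,F$ within $L^1$ distance $\rho_0$ of $\Omega_0$.
\end{corollary}

\begin{proof}
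Otherwise there are counterexamples with $\rho_0\to0$ which collapse to $\Omega_0$. Take $a_j=\Vol(F_j\setminus E_j)$. By \eqref{eq:harnack}, $w_j/a_j$ is locally bounded, and its limit is integrable by Fatou's lemma. This contradicts Proposition \ref{prop:nonconc}.
\end{proof}

\section{Singularities of ordered families}\label{sec:families}

This section proves the following theorem. It is trivial for $n\leq6$, so we assume $n\geq7$.

\begin{theorem}\label{thm:family}
Let $T\subset\R$ be bounded, and let $(E_\tau,h_\tau)\in\M(g,\Lambda)$ for $\tau\in T$. Suppose that $(E_\tau,h_\tau)$ and $(E_{\tau'},h_{\tau'})$ form an ordered pair with gap $(\tau'-\tau)/2$ whenever $\tau<\tau'$. Then, for all $\tau\in T$ outside a Lebesgue null set, $\Sing(\Sigma_\tau)$ is empty if $n\leq10$, and has dimension at most $n-10-\varepsilon$ if $n\geq11$.
\end{theorem}

\subsection{Growth of the excess}

A singular point $x$ is \textbf{$\eta$-pinched at scale $\rho$} if $\rho\leq\eta^2$ and $|\Theta(x,s)-\Theta(x)|\leq\eta$ for all $s\leq\rho/\eta$. It is then $\eta$-pinched at every smaller scale. Every singular point is $\eta$-pinched at some scale. If $x_j$ is $\eta_j$-pinched at scale $\rho_j$ and $\eta_j\to0$, then the rescalings at $(x_j,\rho_j)$ subconverge to a nonflat minimising cone, by the monotonicity formula.

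\begin{lemma}\label{lem:mono}
Let $(E_j,h_j)\in\M(g,\Lambda)$, and let $x_j$ be $\eta_j$-pinched at scale $\rho_j$, where $\eta_j\to0$. Let $S_j$ be the rescaling of $\partial E_j$ at $(x_j,\rho_j)$, in any orthonormal frame, and let $\C\in\Q$. There is a constant $C$, depending on the sequence, such that
\[D(S_j,\C;\B_s)\leq Cs^{7/2}\big(\rho_j^{1/2}+D(S_j,\C;\B_1)\big)\qquad\text{for all }j\text{ and }s\in(0,1].\]
\end{lemma}

\begin{proof}
Put $N_j(s)=(s\rho_j)^{1/2}+s^{-4}D(S_j,\C;\B_s)$, which is at most $2$ for $s\leq1$. Suppose that $\Gamma_j=\sup_{s\leq1}s^{1/2}N_j(s)/N_j(1)$ tends to infinity along a subsequence. Choose $s_j$ at which half of the supremum is attained, and put $e_j=N_j(s_j)$. Since $N_j(s)\leq s^{-4}N_j(1)$, we have $s_j\to0$. Moreover $\rho_j^{1/2}\leq N_j(1)=o(e_j)$, and
\begin{equation}\label{eq:select}
N_j(ss_j)\leq2s^{-1/2}e_j\qquad\text{for }0<s\leq1/s_j.
\end{equation}
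The sets $s_j^{-1}S_j$ subconverge to a cone $\C'$, so $N_j(ss_j)\to D(\C',\C;\B_1)$ for each $s$. Letting $s\to\infty$ in \eqref{eq:select} shows that this limit vanishes. Thus $e_j\to0$, and $\C'=\C$ by the constancy theorem.

Apply Lemma \ref{lem:linearise} to $s_j^{-1}S_j$ at every scale, using \eqref{eq:select}. We obtain a Jacobi field $u$ on $\C$ with $\sup_{\B_1}r^3|u|=1$ and $|u|\leq Cs^3r^{-5/2}$ on $\B_s$ for all $s>0$. This contradicts Lemma \ref{lem:jacobi} part 1.
\end{proof}

\subsection{Cells and their weights}

Fix a family as in Theorem \ref{thm:family} and a number $\dd>n-10-\varepsilon$.

\begin{definition}
A \textbf{cell} with centre $x$ and radius $\rho$ is a set
\[Y\subset\{(x',\tau) : \tau\in T,\ x'\in\Sing(\Sigma_\tau)\cap\overline{B_\rho(x)}\}\]
which contains a pair $(x,\tau)$. It is $\eta$-pinched if $x'$ is $\eta$-pinched in $\partial E_\tau$ at scale $\rho$ for every $(x',\tau)\in Y$. Let $T(Y)$ be its projection to $T$, and let $S_\tau$ be the rescaling of $\partial E_\tau$ at $(x,\rho)$. We set
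\begin{gather*}
V_Y(\tau,\tau')=\rho^{-n-1}\Vol\big((E_\tau\Delta E_{\tau'})\cap B_{2\rho}(x)\big),\qquad
\lambda(Y)=\sup_{\tau\neq\tau'\in T(Y)}\frac{|\tau-\tau'|}{V_Y(\tau,\tau')},\\
e(Y)=\rho^{1/2}+\inf_{\C\in\Q}\ \sup_{\tau\in T(Y)}D(S_\tau,\C;\B_8),
\end{gather*}
with $\lambda(Y)=0$ if $T(Y)$ is a point. The \textbf{weight} of $Y$ is $W(Y)=\lambda(Y)e(Y)$.
\end{definition}

Clearly $e(Y)\leq1+8^4$. Also $\lambda(Y)$ is finite. Indeed, if the quotient diverged along a sequence then $V_Y\to0$, so the two sets would have the same subsequential limit in $B_{2\rho}(x)$. This limit has a regular boundary point in that ball, near which \eqref{eq:harnack} gives $|\tau-\tau'|\leq CV_Y(\tau,\tau')$.

\begin{proposition}[Subdivision]\label{prop:step}
There is $\eta>0$ such that every $\eta$-pinched cell $Y$, of radius $\rho$, has the following properties.
\begin{enumerate}
\item $\diam T(Y)\leq\eta^{-1}W(Y)$.
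\item For some $\theta\in(0,1/8]$, $Y$ is a finite union of cells $Y^i$ of radius $\theta\rho$ such that $\theta^{\dd}\sum_iW(Y^i)\leq W(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $Y_j$, with centre $x_j$ and radius $\rho_j$, is a counterexample for $\eta=1/j$. Then $\lambda(Y_j)>0$. Put $e_j=e(Y_j)$ and rescale at $(x_j,\rho_j)$. Passing to a subsequence, we may choose frames in which a fixed $\C_*\in\Q$ satisfies $D(S_\tau,\C_*;\B_8)\leq e_j$ for all $\tau\in T(Y_j)$.

\textit{Step 1: cone splitting.} We may assume that a member of the family which is singular at the centre converges to a solid cone $\mathbf E$, with boundary $\C=\C_0\times\R^k$. Take any $(x_j',\tau_j')\in Y_j$. Along a subsequence $x_j'\to x'$ and $E_{\tau_j'}\to x'+\mathbf E'$, where $\mathbf E'$ is a cone. The two limits are nested, say $x'+\mathbf E'\subset\mathbf E$. Dilating gives $sx'+\mathbf E'\subset\mathbf E$ for all $s>0$. Hence $\mathbf E'\subset\mathbf E$, and $\mathbf E'=\mathbf E$ by (F2).

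It follows that $x'\cdot\nu$ is a bounded Jacobi field of one sign on $\C$. By Lemma \ref{lem:positive} it vanishes, so $x'$ lies in the spine. Thus the sets $E_\tau$, $\tau\in T(Y_j)$, converge uniformly to $\mathbf E$, and the points of $Y_j$ approach the spine.

\textit{Step 2: separation.} Fix $\alpha\in(0,\alpha(\C))$ and $\theta\leq1/8$. Unless we say otherwise, the constants below do not depend on $\theta$ or on further subsequences. Choose a maximal $\theta$-separated set $\{x_j^i\}$ among the points of $Y_j$. Let $Y^i_j$ be the part of $Y_j$ lying over $\overline{B_\theta(x_j^i)}$. Along a subsequence the number of indices $i$ is constant, and the $x^i_j$ converge to $\theta$-separated points $y^i$ in the closed unit ball of the spine. There are at most $C\theta^{-k}$ of them.

Any choice of $\tau_j<\tau_j'$ in $T(Y_j)$ gives a sequence of ordered pairs collapsing to $\mathbf E$. Put $a_j=V_{Y_j}(\tau_j,\tau_j')$. By \eqref{eq:harnack} and Proposition \ref{prop:nonconc}, along a subsequence,
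\begin{equation}\label{eq:normalised}
w_j/a_j\to w>0,\qquad L_\C w\leq0,\qquad\int_{\C\cap\B_2}w=1.
\end{equation}
By Lemma \ref{lem:positive},
\[\frac{V_{Y_j^i}(\tau_j,\tau_j')}{V_{Y_j}(\tau_j,\tau_j')}\to\theta^{-n-1}\int_{\C\cap\B_{2\theta}(y^i)}w\geq c\,\theta^{-1-\alpha}.\]
Since the choice of $\tau_j,\tau_j'$ was arbitrary, for large $j$ we have
\begin{equation}\label{eq:lambda}
\lambda(Y_j^i)\leq C\theta^{1+\alpha}\lambda(Y_j).
\end{equation}

\textit{Step 3: the case $\inf_je_j>0$.} Here $\C\notin\Q$, since otherwise Step 1 would give $e_j\to0$. We have $e(Y_j^i)\leq Ce_j$, and so
\[\theta^\dd\sum_iW(Y_j^i)\leq C\theta^{\dd+1+\alpha-k}W(Y_j).\]
By \eqref{eq:gap} the exponent is positive when $\alpha$ is close to $\alpha(\C)$. Part 2 therefore holds for a small fixed $\theta$ and large $j$. Also $\diam T(Y_j)\leq C\lambda(Y_j)\leq C'W(Y_j)$, so part 1 holds for large $j$. This is a contradiction.

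\textit{Step 4: linearisation when $e_j\to0$.} Now $\C=\C_*\in\Q$, $k=n-7$ and $\alpha(\C)=2$. In \eqref{eq:normalised} we have $w_j\leq Ce_j$ at a fixed regular point, so $a_j/e_j$ is bounded. Choosing $\tau_j'-\tau_j\geq\frac12\diam T(Y_j)$ shows that part 1 holds for infinitely many $j$. We pass to these and establish part 2.

Take any $(x_j',\tau_j')\in Y_j$, and write $x_j'=(z_j,y_j)\to(0,y')$ along a subsequence. By Lemma \ref{lem:linearise}, the graph functions of $S_{\tau_j'}$, divided by $e_j$, subconverge to a Jacobi field $u'$ with $|u'|\leq Cr^{-5/2}$ on $\B_4$. We call $(y',u')$ a \textit{limit pair}.

After rescaling, normal coordinates at $x_j'$ differ from a translate of those at $x_j$ by $O(\rho_j^2)=o(e_j)$. As $r^3d_\C$ is locally Lipschitz, this error is negligible in every excess below. For the same reason, $D(S_{\tau_j'},x_j'+\C;\B_1(x_j'))\leq C(e_j+|z_j|)$. Lemma \ref{lem:mono} at $x_j'$ then gives, for each fixed $s<1$ and large $j$,
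\begin{equation}\label{eq:recentre}
D(S_{\tau_j'},x_j'+\C;\B_s(x_j'))\leq C's^{7/2}(e_j+|z_j|),
\end{equation}
where $C'$ may depend on the sequence but not on $s$.

Suppose that $|z_j|/e_j\to\infty$ along a subsequence. Applying Lemma \ref{lem:linearise} with $|z_j|$ in place of $e_j$, we get a unit vector $\xi\in\R^8$ with $r^3|\xi\cdot\nu|\leq C's^{7/2}$ on $\B_s(y')$. This is impossible for small $s$. We may thus assume that $z_j/e_j\to\xi$, and \eqref{eq:recentre} gives
\[r^3|u'-\xi\cdot\nu|\leq C'(1+|\xi|)s^{7/2}\quad\text{on }\B_s(y').\]
By Lemma \ref{lem:jacobi} part 2, the trace $\hat u'$ vanishes at $y'$ together with its first and second derivatives. Put $c'=|\nabla^3\hat u'(y')|\leq C$. The same lemma provides a Killing field $X'$ with $X'(0,y')=\xi$ and
\begin{equation}\label{eq:taylor}
r^3|u'-X'\cdot\nu|\leq Cs^4(c'+s^{1/3})\quad\text{on }\B_s(y'),\ s\leq1.
\end{equation}

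Let $(y'',u'')$ be a second limit pair, taken along a further subsequence. Since the family is nested, $u'-u''$ has a sign. Apply Lemma \ref{lem:jacobi} part 3 to this difference at $y''$, where $\hat u''$ and $\nabla^2\hat u''$ vanish. We find
\begin{equation}\label{eq:two}
\sup_{\B_2}r^2|u'-u''|+|\nabla^2\hat u'(y'')|\leq C|\hat u'(y'')|\leq C\big(c'|y''-y'|^3+|y''-y'|^4\big).
\end{equation}

\textit{Step 5: counting.} Pass to a subsequence along which each centre $x_j^i$ gives a limit pair $(y^i,u^i)$, with corresponding $c^i$ and $X^i$. Let $\Xi^i$ be the skew-symmetric linear part of $X^i$. To estimate $e(Y_j^i)$ we use the cone $x_j^i+\exp(e_j\Xi^i)\C$. It is the image of $\C$ under a rigid motion $x\mapsto x+e_jX^i(x)+o(e_j)$.

Every limit pair $(y'',u'')$ arising from $Y_j^i$ has $|y''-y^i|\leq\theta$. By \eqref{eq:taylor} and \eqref{eq:two},
\[r^3|u''-X^i\cdot\nu|\leq C\theta^4(c^i+\theta^{1/3})\quad\text{on }\B_{8\theta}(y^i).\]
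Lemma \ref{lem:linearise} now yields
\begin{equation}\label{eq:excess}
\limsup_{j\to\infty}\frac{e(Y^i_j)}{e_j}\leq\theta^{1/2}+C(c^i+\theta^{1/3}).
\end{equation}

Suppose that $c^i>\theta^{1/3}$, and let $|y^l-y^i|\leq2\theta^{2/3}$. Taylor's theorem and \eqref{eq:two} give
\[|\nabla^3\hat u^i(y^i)(y^l-y^i,\cdot,\cdot)|\leq|\nabla^2\hat u^i(y^l)|+C|y^l-y^i|^2\leq C\theta^{4/3}.\]
So all such $y^l$ lie within $C\theta$ of one hyperplane of $\R^k$, and there are at most $C\theta^{-(k-1)/3}$ of them. The unit ball of $\R^k$ is covered by $C\theta^{-2k/3}$ balls of radius $\theta^{2/3}$. Hence at most $C\theta^{1/3-k}$ indices have $c^i>\theta^{1/3}$, and
\[\sum_i(c^i+\theta^{1/3})\leq C\theta^{1/3-k}.\]
Combining this with \eqref{eq:lambda} and \eqref{eq:excess}, we obtain for large $j$
\[\theta^\dd\sum_iW(Y^i_j)\leq C\theta^{\dd+1+\alpha+1/3-(n-7)}W(Y_j).\]
Since $\dd>n-10-1/3$, the exponent is positive for $\alpha$ close to $2$. Part 2 therefore holds for a small fixed $\theta$, which is the final contradiction.
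\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Take $\eta$ from Proposition \ref{prop:step}. The set of all singular pairs $(x,\tau)$ is a countable union of $\eta$-pinched cells. Let $Y$ be one of them, with radius $\rho$. Subdividing $l$ times writes $Y$ as a finite union of $\eta$-pinched cells $Y^i$, with radii $\rho_i\leq8^{-l}\rho$, such that
\[\sum_i\rho_i^\dd\,\diam T(Y^i)\leq\eta^{-1}\rho^\dd W(Y).\]
If $n\leq10$ we may take $\dd<0$. Letting $l\to\infty$ then shows that $T(Y)$ is null.

If $n\geq11$, let $J_i$ be the smallest closed interval containing $T(Y^i)$. The functions $\sum_i\rho_i^\dd\mathbf 1_{J_i}$ are bounded in $L^1(\R)$, uniformly in $l$. By Fatou's lemma their lower limit is finite almost everywhere. Hence $\mathcal H^\dd(\{x:(x,\tau)\in Y\})<\infty$ for almost every $\tau$. Let $\dd$ decrease to $n-10-\varepsilon$ along a sequence.
\end{proof}

\section{Isoperimetric regions and ordered families}\label{sec:iso}

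Throughout this section we fix $(g_0,t_0,\Omega_0)\in\mathcal T$, with mean curvature $H_0$ and with $\Lambda_0$ as in (F4). For a bounded function $h$ we write
\[\A^g_h(E)=\Per_g(E)-\int_Eh\,d\Vol_g.\]
This functional is submodular: $\A^g_h(E\cup F)+\A^g_h(E\cap F)\leq\A^g_h(E)+\A^g_h(F)$.

\subsection{Removing the volume constraint}

\begin{lemma}\label{lem:rough}
Given $\Lambda_1$, there are $C_0,\eta_0>0$ with the following property. Let $(g,t,\Omega)\in\mathcal T$ be close to $(g_0,t_0,\Omega_0)$, with mean curvature $H$. Let $F$ be a $\Lambda_1$-almost minimiser with mean curvature bounded by $\Lambda_1$ and with $\Vol_{g_0}(F\Delta\Omega_0)\leq\eta_0$. Then
\[\A^g_H(F)-\A^g_H(\Omega)\geq-C_0\Vol_g(F\Delta\Omega)^2.\]
\end{lemma}

\begin{proof}
Put $v=\Vol_g(F\Delta\Omega)$. By (F1) and (F4), in a fixed chart about a regular point of $\partial\Omega_0$ the two boundaries are graphs of functions $u$ and $u+w$. Here $u$ is bounded in $C^3$, $w$ is bounded in $C^1$, and $\int|w|\leq Cv$. Fix a bump function $b\geq0$ in the chart. Subtracting the two mean curvature equations and testing with $w$ times the square of a cutoff gives
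\[\int_{\mathrm{spt}\,b}|\nabla w|^2\leq C\int(w^2+|w|)\leq Cv.\]
The first variation of $\A_H^g$ in the direction $b$ vanishes at $u$. Expand it about $u$, and integrate the term linear in $\nabla w$ by parts. This shows that at $u+w$ it is bounded by $C\int_{\mathrm{spt}\,b}(|w|+|\nabla w|^2)\leq Cv$.

Replacing $w$ by $w+\sigma b$, for a suitable $|\sigma|\leq Cv$, gives a set $F'$ of volume $t$. Therefore $\A^g_H(\Omega)\leq\A_H^g(F')\leq\A_H^g(F)+Cv|\sigma|+C\sigma^2$.
\end{proof}

\begin{lemma}\label{lem:obstacle}
Let $(\Omega,h)\in\M(g,\Lambda)$ and $\delta>0$. Let $F$ minimise $\A^g_{h+\delta}$ among sets containing $\Omega$. Then $F$ is an almost minimiser, with a constant controlled by that of $\Omega$ and by $\sup|h|+\delta$. Its regular part has mean curvature $h+\delta$. The same holds, with $h-\delta$, for minimisers of $\A^g_{h-\delta}$ among subsets of $\Omega$.
\end{lemma}

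\begin{proof}
Given a local competitor $G$ for $F$, compare $F$ with $G\cup\Omega$ and $\Omega$ with $G\cap\Omega$. Adding the two inequalities and using submodularity gives almost minimality.

It remains to show that no regular point of $\partial F$ lies in $\partial\Omega$. Such a point would be regular for $\partial\Omega$, by (F1). Near it, $\partial F$ has mean curvature at least $h+\delta$ in the weak sense, since enlarging $F$ is allowed. The difference of the graph functions would be a nonnegative strict supersolution of a linear elliptic equation, with a zero. The weak Harnack inequality \cite[Theorem 8.18]{GT01} forbids this. The last statement follows by taking complements.
\end{proof}

We now construct the penalty. Until configurations are introduced below, all quantities refer to $g_0$.

Put $\Lambda_*=\Lambda_0+|H_0|+1$. All the functions $h\pm\delta$ below are bounded by $2\Lambda_*+2$, and all conformal factors are close to $1$ in $C^1$. Such a conformal change preserves almost minimality and mean curvature bounds, with controlled constants. By (F4) and Lemma \ref{lem:obstacle} we can therefore fix, in advance, one constant $\Lambda_1$ which serves for every minimiser considered below. Take $C_0,\eta_0$ from Lemma \ref{lem:rough}, decreasing $\eta_0$ so that $8(C_0+1)\eta_0\leq\Lambda_*$.

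Let $d$ be the signed distance to $\partial\Omega_0$, negative in $\Omega_0$. By the density bounds there is $A\geq\Per(\Omega_0)$ with $\Vol\{|d|\leq s\}\leq As$ for all $s$. Fix
\[\kappa\geq\max\{16A(C_0+1),\ A\Lambda_*^2/\eta_0\},\qquad\beta=\max\{-\Lambda_*,\min\{\kappa d,\Lambda_*\}\}.\]
On at least half of any set $G$ we have $|d|\geq\Vol(G)/2A$. Hence
\begin{equation}\label{eq:tube}
\int_G|\beta|\geq4(C_0+1)\Vol(G)^2\qquad\text{if }\Vol(G)\leq\eta_0.
\end{equation}

\textit{The set $\Omega_0$ is the only minimiser of $\A_{H_0-\beta}$.} Indeed, let $F$ be a minimiser and put $v=\Vol(F\Delta\Omega_0)$. Then
\[0\geq\A_{H_0}(F)-\A_{H_0}(\Omega_0)+\int_{F\Delta\Omega_0}|\beta|\geq-(\Lambda_*-1)v+\Lambda_*(v-A\Lambda_*/\kappa),\]
so $v\leq\eta_0$. The first inequality, Lemma \ref{lem:rough} and \eqref{eq:tube} now force $v=0$.

\bigskip

Next we switch the penalty off near the singular set. For $\rho>0$ let $\zeta:M\to[0,1]$ be smooth, equal to $0$ on $B_{\rho/2}(\Sing(\Sigma_0))$ and to $1$ outside $B_\rho(\Sing(\Sigma_0))$, with $|\nabla\zeta|\leq C/\rho$. Put
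\[h_0=H_0-\zeta\beta.\]
Since $|\beta|\leq\kappa\rho$ where $\zeta\neq1$, we have $|h_0-(H_0-\beta)|\leq\kappa\rho$, and the Lipschitz norm of $h_0$ is bounded \textit{independently of $\rho$}. Fix $\Lambda\geq\Lambda_1$ exceeding twice this bound plus $2$, and take $\rho_0$ from Corollary \ref{cor:quarter}. By uniqueness and compactness, we can then fix $\rho\leq\min\{\rho_0,1/\kappa\}$ so small that
\begin{equation}\label{eq:close}
\A_{h_0}(F)\leq\A_{h_0}(\Omega_0)+\kappa\rho\Vol(M)\quad\Longrightarrow\quad\Vol(F\Delta\Omega_0)\leq\min\{\rho_0,\eta_0\}.
\end{equation}

Choose compact domains $K_0,K,K'\subset\Sigma_0$, each in the interior of the next, such that $K_0$ contains $\Sigma_0\setminus B_{\rho/4}(\Sing(\Sigma_0))$. Let $(p,s)$ be Fermi coordinates on a tube over $K'$, so thin that $\beta=\kappa s$ there. Let $0\leq\chi(s)\leq1$ be a cutoff within this tube, equal to $1$ near $s=0$. For smooth $\psi$ supported in $K$, set
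\[f_\psi=-\tfrac1n\,s\,\chi(s)\psi(p)\in C^\infty(M).\]

A \textbf{configuration} is a tuple $(g,\psi,t,\Omega)$ with $(e^{2f_\psi}g,t,\Omega)\in\mathcal T$. We only consider those close to $(g_0,0,t_0,\Omega_0)$, where $g$ and $\psi$ carry the $C^\infty$ topology. Then $\partial\Omega$ meets the tube in the graph $s=u(p)$ of a function $u$ which is small in $C^\infty(K')$.

Let $H$ be the mean curvature of $\partial\Omega$ for $e^{2f_\psi}g$, and let $\nu$ be its normal for $g$. On the graph, its mean curvature for $g$ is $e^{f_\psi}H-n\,df_\psi(\nu)=H+\psi+R$, where
\begin{equation}\label{eq:R}
R=(e^{-u\psi/n}-1)H+\psi\,(ds(\nu)-1)+u\,d\psi(\nu).
\end{equation}
Elsewhere it is $H$, and there $\zeta=0$. Define
\begin{equation}\label{eq:h}
\phi=\psi+R+\kappa\,\zeta(\cdot,u)\,u,\qquad h=H-\zeta\beta+\chi(s)\phi(p).
\end{equation}
The function $\phi$ is supported in $K$ and small in $C^1$, and $h$ restricts to the $g$-mean curvature of $\partial\Omega$. Thus $(\Omega,h)\in\M(g,\Lambda)$.

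\begin{proposition}[Unconstrained minimality]\label{prop:growth}
There is $c>0$ such that every configuration sufficiently close to $(g_0,0,t_0,\Omega_0)$ satisfies
\begin{equation}\label{eq:growth}
\A_h^g(G)-\A_h^g(\Omega)\geq c\,\Vol_g(G\Delta\Omega)^2\qquad\text{for all Caccioppoli sets }G.
\end{equation}
\end{proposition}

\begin{proof}
Let $F$ be either of the minimisers in Lemma \ref{lem:obstacle}, and put $v=\Vol_g(F\Delta\Omega)$. It suffices to find $\delta_0>0$ such that
\begin{equation}\label{eq:claim}
\A^g_h(F)-\A^g_h(\Omega)\geq v^2\qquad\text{whenever }\delta\leq\delta_0.
\end{equation}
Indeed, for $G\supset\Omega$ the minimality of $F$ then gives
\[\A^g_h(G)-\A^g_h(\Omega)-\delta\Vol_g(G\setminus\Omega)\geq v^2-\delta v\geq-\delta^2/4.\]
Taking $\delta$ to be a small fixed multiple of $\Vol_g(G\setminus\Omega)$ proves \eqref{eq:growth} for such $G$. Subsets of $\Omega$ are treated in the same way. The general case follows by submodularity, applied to $G$ and $\Omega$.

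\textit{The base configuration.} Here $h=h_0$. Let $\delta\leq\kappa\rho$. By Lemma \ref{lem:obstacle}, $F$ and $\Omega_0$ form an ordered pair in $\M(g_0,\Lambda)$. By \eqref{eq:close} and Corollary \ref{cor:quarter}, three quarters of the volume of $F\Delta\Omega_0$ lies in $\{\zeta=1\}$. Lemma \ref{lem:rough} and \eqref{eq:tube} give
\[\A_{h_0}(F)-\A_{h_0}(\Omega_0)\geq-C_0v^2+4(C_0+1)(3v/4)^2\geq v^2.\]
So \eqref{eq:growth} holds at the base configuration. In particular, $\Omega_0$ is the only minimiser of $\A^{g_0}_{h_0}$.

\textit{Nearby configurations.} Suppose that \eqref{eq:claim} fails for configurations tending to the base one, with $\delta_j\to0$ and minimisers $F_j$. Since
\[\A^{g_j}_{h_j\pm\delta_j}(F_j)\leq\A^{g_j}_{h_j\pm\delta_j}(\Omega_j)\to\A^{g_0}_{h_0}(\Omega_0),\]
uniqueness gives $F_j\to\Omega_0$. Thus $\partial F_j$ is the graph of a function $u_j+w_j$ over $K'$, where $w_j$ has a sign. By \eqref{eq:harnack}, $\|w_j\|_{C^1(K)}\leq Cv_j$. By Corollary \ref{cor:quarter}, $\int\zeta|w_j|\geq(3/4-o(1))v_j$. The Cauchy--Schwarz inequality then gives $\int\zeta w_j^2\geq v_j^2/2A$ for large $j$.

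Write $g_j'=e^{2f_{\psi_j}}g_j$ and $\mathcal E_j=\A^{g_j}_{h_j}-\A^{g_j'}_{H_j}$. Near $\partial\Omega_0$, the two functionals have the same integrands outside the tube over $K$. So $\mathcal E_j$, on the sets in question and up to a constant, is a first-order integral functional of the graph function on $K$. Its integrand converges, with its derivatives up to second order in the height $s$ and the gradient, to
\[\int_0^s\kappa\,\zeta(p,s')\,s'\,J(p,s')\,ds',\]
where $J$ is the Jacobian of the Fermi coordinates and $J(p,0)=1$. Both functionals are stationary at $\Omega_j$, and hence so is $\mathcal E_j$. By Taylor's theorem,
\[\mathcal E_j(F_j)-\mathcal E_j(\Omega_j)=\frac\kappa2\int\zeta w_j^2+o(v_j^2)\geq\big(4(C_0+1)-o(1)\big)v_j^2.\]
Adding the inequality of Lemma \ref{lem:rough} for $g_j'$ gives \eqref{eq:claim} for large $j$, a contradiction.
\end{proof}

\subsection{A Lipschitz parametrisation}

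Call a triple \textbf{exceptional} if $n\leq10$ and $\Sing(\Sigma)\neq\emptyset$, or if $n\geq11$ and $\dim\Sing(\Sigma)>n-10-\varepsilon$. By (F1) the singular set is upper semicontinuous on $\mathcal T$. In the first case the exceptional triples thus form a closed set. In the second they form the countable union of the closed sets
\[\{\mathcal H^\dd_\infty(\Sing(\Sigma))\geq1/l\},\qquad l\in\mathbb N,\quad \dd>n-10-\varepsilon\text{ rational},\]
where the Hausdorff content is taken in a fixed background metric.

\begin{proposition}\label{prop:null}
There are a finite-dimensional space $\mathcal V$ of smooth functions supported in $K$, a number $\sigma>0$ and a neighbourhood $\mathcal U$ of $g_0$ with the following property. For each $g\in\mathcal U$ and almost every $(\psi,t)\in\mathcal V\times\R$ with $\|\psi\|_\infty\leq\sigma$ and $|t-t_0|\leq\sigma$, no triple $(e^{2f_\psi}g,t,\Omega)$ with $\Vol_{g_0}(\Omega\Delta\Omega_0)\leq\sigma$ is exceptional.
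\end{proposition}

\begin{proof}
Consider two configurations as in Proposition \ref{prop:growth} with the same $g$, and mark the second with primes. Put
\[\Upsilon=|H-H'|+\|\phi-\phi'\|_\infty,\qquad\text{so that}\quad\|h-h'\|_\infty\leq\Upsilon.\]
Testing \eqref{eq:growth} for each region with the other, and adding, gives $2c\Vol_g(\Omega\Delta\Omega')\leq\Upsilon$. The difference $u-u'$ solves a linear elliptic equation on $K'$ whose right side is bounded by $\Upsilon$. Interior estimates therefore give
\begin{equation}\label{eq:lip}
\Vol_g(\Omega\Delta\Omega')+\|u-u'\|_{C^1(K)}+\|\kappa\zeta(\cdot,u)u-\kappa\zeta(\cdot,u')u'\|_{C^1(K)}\leq C_1\Upsilon.
\end{equation}

We choose $\mathcal V$ only now. Take a fine net $\{p_i\}$ in $K_0$. Take smooth functions $\psi_i\geq0$, with small supports in $K$, such that $\psi_i(p_l)=\delta_{il}$ and $\sum\psi_i\leq1$, with equality on $K_0$. Let $\mathcal V$ be their span, and set $\pi w=\sum w(p_i)\psi_i$. This is a projection onto $\mathcal V$ of norm one in $C^0$. If the net is fine enough, then
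\begin{equation}\label{eq:interp}
\|w-\pi w\|_\infty\leq\frac1{6C_1}\|w\|_{C^1(K)}\qquad\text{for }w\text{ supported in }K_0.
\end{equation}

Restrict to $\psi\in\mathcal V$, where all norms are equivalent. In \eqref{eq:R}, the coefficients of $\psi$ and $d\psi$ tend to zero as the configuration approaches the base one. The derivatives of $R$ with respect to $(u,\nabla u,H)$ are $O(\|\psi\|_{C^1})$. Given $\eta>0$, by \eqref{eq:lip} we can thus choose $\sigma$ and $\mathcal U$ so that
\[\|R-R'\|_\infty\leq\eta\,(\|\psi-\psi'\|_\infty+\Upsilon).\]
For small $\eta$, \eqref{eq:h} and \eqref{eq:lip} first give $\|\psi-\psi'\|_\infty\leq2(C_1+2)\Upsilon$, and then $\|R-R'\|_\infty\leq\Upsilon/12$. Since $1-\pi$ annihilates $\psi-\psi'$, and $\zeta(\cdot,u)u$ is supported in $K_0$, \eqref{eq:interp} gives $\|(1-\pi)(\phi-\phi')\|_\infty\leq\Upsilon/3$. Rearranging,
\begin{equation}\label{eq:cone}
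\|\phi-\phi'\|_\infty\leq\tfrac32\|\pi\phi-\pi\phi'\|_\infty+\tfrac12|H-H'|.
\end{equation}
Also $|t-t'|\leq C(\Vol_g(\Omega\Delta\Omega')+\|\psi-\psi'\|_\infty)\leq C\Upsilon$.

Fix $g\in\mathcal U$. The configurations allowed in the statement form a compact set. The map sending each of them to $(H,\pi\phi)\in\R\times\mathcal V$ is continuous, and by the above estimates it is injective. Moreover, $(\psi,t)$ is a Lipschitz function of $(H,\pi\phi)$. Let $Z\subset\R\times\mathcal V$ be the image of the exceptional configurations. It is $\sigma$-compact, and hence measurable.

Suppose that $\pi\phi=\pi\phi'$ and $H<H'$. By \eqref{eq:h} and \eqref{eq:cone},
\[\tfrac12(H'-H)\leq h'-h\leq\tfrac32(H'-H).\]
Compare $\Omega$ with $\Omega\cap\Omega'$, and $\Omega'$ with $\Omega\cup\Omega'$, in \eqref{eq:growth}. Adding the inequalities gives $\int_{\Omega\setminus\Omega'}(h'-h)\leq0$, so $\Omega\subset\Omega'$. The configurations with a given value of $\pi\phi$, indexed by $\tau=H$, thus satisfy the hypotheses of Theorem \ref{thm:family} in the metric $g$.

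It follows that $Z$ meets every line parallel to the $\R$ factor in a null set, so $Z$ is null by Fubini's theorem. Its Lipschitz image in $\mathcal V\times\R$, a space of the same dimension, is null as well.
\end{proof}

\subsection{Nondegeneracy}

For regular triples we use the bumpy metrics argument of \cite{Wh91}; see also \cite{CES23}.

\begin{lemma}\label{lem:sard}
If $\Sing(\Sigma_0)=\emptyset$, then Proposition \ref{prop:null} holds, for another choice of $\mathcal V,\sigma,\mathcal U$, with ``degenerate'' in place of ``exceptional''.
\end{lemma}

\begin{proof}
Here $K=\Sigma_0$, and all nearby isoperimetric boundaries are small smooth graphs over it. Take $\mathcal V=\ker L_{\Sigma_0}$. Let $\Psi_g(u,H,\psi)\in C^{0,1/2}(\Sigma_0)$ be the mean curvature, in $e^{2f_\psi}g$, of the graph of $u\in C^{2,1/2}(\Sigma_0)$, minus $H$. At the base configuration its differential is
\[(\dot u,\dot H,\dot\psi)\mapsto-L_{\Sigma_0}\dot u-\dot H-\dot\psi,\]
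which is surjective and Fredholm of index $\dim\mathcal V+1$. For $g$ near $g_0$, the zeros of $\Psi_g$ in a fixed neighbourhood of $(0,H_0,0)$ thus form a smooth manifold of that dimension. Send each zero to $(\psi,t)\in\mathcal V\times\R$, where $t$ is the enclosed volume. The critical points of this map are exactly the degenerate hypersurfaces, so Sard's theorem applies.
\end{proof}

\section{Proof of Theorems \ref{thm:main} \& \ref{thm:high}}\label{sec:proof}

Call a triple \textbf{bad} if it is exceptional, or if $n\leq10$ and its boundary is smooth and degenerate. Call a pair bad if it is the projection of a bad triple.

Each triple has a closed neighbourhood
\[\mathcal N=\{(g,t,\Omega)\in\mathcal T : g\in\mathcal U',\ |t-t_0|\leq\sigma,\ \Vol_{g_0}(\Omega\Delta\Omega_0)\leq\sigma\}\]
with $\mathcal U'\subset\mathcal U$ closed, where $\mathcal U,\sigma$ come from Proposition \ref{prop:null}. We may assume that $\mathcal U'\times[t_0-\sigma,t_0+\sigma]\subset\mathcal P$. Each regular triple has such a neighbourhood coming from Lemma \ref{lem:sard}, in which degeneracy is a closed condition. The space $\mathcal T$ is second countable. So the bad triples form a countable union of closed sets $\mathcal Z$, each of which consists either of exceptional triples in a neighbourhood of the first kind, or of degenerate triples in one of the second kind.

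Fix one such $\mathcal Z$. By (F4), $\Pi(\mathcal Z)$ is closed. Its slices $Z_g=\{t:(g,t)\in\Pi(\mathcal Z)\}$ lie in a fixed compact interval, so their Lebesgue measure $|Z_g|$ is upper semicontinuous in $g$. The sets
\[\mathcal O_l=\{g\in\mathcal G:|Z_g|<1/l\}\]
are therefore open. If $g\notin\mathcal O_l$ then $g\in\mathcal U$. By Proposition \ref{prop:null} or Lemma \ref{lem:sard}, together with Fubini's theorem, $e^{2f_\psi}g\in\mathcal O_l$ for almost every small $\psi\in\mathcal V$. Hence $\mathcal O_l$ is dense in $\mathcal G$ and in every conformal class.

Intersect over all $l$ and all $\mathcal Z$. For a generic metric, in $\mathcal G$ or in a given conformal class, the bad volumes then form a null set. By the Baire category theorem, the pairs which are not bad are dense. They form a $G_\delta$ set, since each $\Pi(\mathcal Z)$ is closed.

If $n\leq10$, then having smooth nondegenerate boundary is an open condition on $\mathcal T$, by (F1) and (F4). As $\Pi$ is proper, the bad pairs form a closed subset of $\mathcal P$. This proves parts 1 and 3 of both theorems.

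For part 2, note that $(g,t)$ is bad if and only if $(a^2g,a^{n+1}t)$ is bad, for any constant $a>0$. If pairs $(g_j,t_j)$ which are not bad converge to $(g,t)$, then the pairs $((t/t_j)^{2/(n+1)}g_j,t)$ have the same two properties. This rescaling preserves conformal classes. So for fixed $t$, the metrics for which $(g,t)$ is not bad form a dense $G_\delta$ set, which is open when $n\leq10$. \qed

\appendix
\counterwithin{lemma}{section}

\section{Results for minimising cones}\label{sec:cones}

\subsection{Positive supersolutions}

The following is a form of the growth estimates in \cite{S08,W24,CMS24}.

\begin{lemma}\label{lem:positive}
Let $\C$ be a nonflat minimising hypercone and let $0<\alpha<\alpha(\C)$. There is $c>0$ with the following property. If $w\geq0$ is locally $W^{2,p}$ on the regular part of $\C$ for all $p<\infty$, and $L_\C w\leq0$, then
\[\int_{\C\cap\B_\theta(y_0)}w\geq c\,\theta^{n-\alpha}\int_{\C\cap\B_2}w\]
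for all $\theta\leq1/2$ and all $y_0$ in the spine with $|y_0|\leq1$.
\end{lemma}

\begin{proof}
Normalise the integral on the right to be $1$. By (F2), $w\geq c$ in $\B_4$. Choose a smooth compact domain in the regular part of the link of $\C_0$ whose first Dirichlet eigenvalue is at most $-\alpha(m-2-\alpha)$. Let $\varphi\geq0$ be its first eigenfunction, and put
\[U(r,y)=r^\alpha\int w(r\omega,y)\varphi(\omega)\,d\omega.\]
By Green's formula, in which the boundary term has a favourable sign,
\[\mathcal LU:=U_{rr}+\frac{m-1-2\alpha}rU_r+\Delta_yU\leq0,\qquad\text{where }m-1-2\alpha>1.\]
Work on $\{0<r<r_0,\ |y-y_0|<1\}$ with $r_0=(2n)^{-1/2}$. The function $b=1-2|y-y_0|^2+2nr^2$ satisfies $\mathcal Lb\geq0$ and $b\leq2$, and is nonpositive where $|y-y_0|=1$. Where $r=r_0$ we have $U\geq2c'$, for a constant $c'>0$ independent of $w$. Since $\mathcal L\log(1/r)\leq0$, the minimum principle gives $U-c'b+\eta\log(1/r)\geq0$ for every $\eta>0$. Thus $U\geq c'/2$ for $r<r_0$ and $|y-y_0|\leq1/2$. Integrating over $\{r<r_0\theta,\ |y-y_0|<\theta/2\}$ proves the lemma.
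\end{proof}

\subsection{Quadratic cylinders}

From now on $\C\in\Q$, and constants depend only on $n$ unless we indicate otherwise.

\begin{lemma}\label{lem:linearise}
Let $S_j$ be rescalings at $(x_j,\rho_j)$ of boundaries of elements of $\M(g,\Lambda)$, converging to $\C$. Suppose that $e_j\to0$, $\rho_j=o(e_j)$ and $D(S_j,\C;\B_8)\leq e_j$. Then, along a subsequence, the graph functions of $S_j$ divided by $e_j$ converge locally in $C^2$, away from the spine, to a Jacobi field $u$ on $\C\cap\B_8$. It satisfies $|u|\leq Cr^{-5/2}$ on $\B_4$.

Moreover, let $X$ be a Killing field, and let $\C_j$ be the image of $\C$ under a rigid motion $x\mapsto x+e_jX(x)+o(e_j)$. If $x_j'$ tends to a point $y$ of the spine and $\B_s(y)\Subset\B_4$, then
\[e_j^{-1}D(S_j,\C_j;\B_s(x_j'))\to\sup_{\C\cap\B_s(y)}r^3|u-X\cdot\nu|.\]
\end{lemma}

\begin{proof}
We first prove an estimate for a single boundary $S$. Suppose that on $\B_1$ the metric is within a small number $\eta$ of the Euclidean one in $C^1$, and that the mean curvature of $S$ is at most $\eta$ in absolute value. We claim that
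\begin{equation}\label{eq:barrier}
\sup_{S\cap\B_{1/2}}r^{5/2}d_\C\leq C\big(D(S,\C;\B_1)+\eta\big).
\end{equation}

Each side of $\C$ has the form $O=\{q|a|^2>p|b|^2\}$, where $z=(a,b)$ and $(p,q)$ is $(3,3)$, $(2,4)$ or $(4,2)$. Following \cite{L17}, on $O$ we put
\[\Phi=|a|^{7/2}(1-\tau),\qquad\tau=\frac{p|b|^2}{q|a|^2}\in[0,1).\]
Then $\Phi\simeq r^{5/2}d_\C$, $|\nabla\Phi|\simeq r^{5/2}$ and $|\nabla^2\Phi|\leq Cr^{3/2}$. Direct differentiation gives, where $|a|=1$,
\[|\nabla\Phi|^3\,\mathrm{div}\frac{\nabla\Phi}{|\nabla\Phi|}=\frac p{8q}(1-\tau)\big[3q(7-3\tau)^2+48p\tau-84\tau-196\big].\]
In all three cases the bracket decreases on $[0,1]$ to the value $8$. By homogeneity, the trace of $\nabla^2\Phi$ on $(\nabla\Phi)^\perp$ is at least $c\,r^{1/2}d_\C$.

Put $\ell=1-|x|^2$, and let $\lambda$ be the supremum of $\ell\Phi$ on $S\cap O\cap\B_1$. If $\lambda>0$, it is attained at a point $x$ of this set. Let $c_1$ be a small constant. If $r\geq c_1\ell$ at $x$, then $\lambda\leq Cr^3d_\C\leq CD(S,\C;\B_1)$.

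Suppose instead that $r<c_1\ell$. The function $\Phi-\lambda/\ell$ has a local maximum on $S$ at $x$. At that point,
\[|\nabla(\lambda/\ell)|\leq Cr^{5/2}d_\C/\ell,\qquad|\nabla^2(\lambda/\ell)|\leq Cr^{5/2}d_\C/\ell^2.\]
So the gradient of $\Phi-\lambda/\ell$ does not vanish, and $x$ is a regular point by (F1). The tangent plane of $S$ at $x$ makes an angle at most $Cd_\C/\ell$ with $(\nabla\Phi)^\perp$. Therefore
\[0\geq\Delta_S(\Phi-\lambda/\ell)\geq r^{1/2}d_\C\Big(c-C\frac r\ell-C\frac{r^2}{\ell^2}\Big)-C\eta r^{3/2}.\]
For small $c_1$ this gives $d_\C\leq C\eta r$, and so $\lambda\leq C\eta$. This proves \eqref{eq:barrier}.

Apply \eqref{eq:barrier} to $S_j$ on $\B_8$, where $\eta=O(\rho_j)=o(e_j)$. We get $r^{5/2}d_\C\leq Ce_j$ on $S_j\cap\B_4$. Away from the spine, all the asserted convergences follow from Schauder estimates. In $\B_4\cap\{r\leq\sigma\}$ we have $r^3d_\C\leq C\sigma^{1/2}e_j$ on $S_j$. Replacing $\C$ by $\C_j$ changes this quantity by at most $C(X)\sigma^3e_j$ for large $j$. Letting $\sigma\to0$ completes the proof.
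\end{proof}

We now describe the limits $u$; compare \cite{S94,CMSW25}. The link of $\C_{p,q}$ is $\mathbb S^p(\sqrt{p/6})\times\mathbb S^q(\sqrt{q/6})$, and $|\mathrm{I\!I}|^2=6$ on it. Using spherical harmonics, the eigenvalues of $-(\Delta+6)$ below $9$ are $-6$, $0$ and $6$. They equal $\gamma^2+5\gamma$ for $\gamma=-2$, $0$ and $1$ respectively. The first eigenspace is spanned by $\varphi_0=1$. The second consists of the functions $\xi\cdot\nu$ with $\xi\in\R^8$. The third consists of the normal components of rotations of $\R^8$. Let $\{\varphi_i\}$ be an orthogonal basis of eigenfunctions for these three spaces, with exponents $\gamma_i$.

Let $u$ be a Jacobi field on $\C\cap\B_4$ with $|u|\leq r^{-5/2}$. Projecting on each link, write
\[u=\sum_ir^{\gamma_i}v_i(r,y)\varphi_i+u^\perp.\]
Then $v_i$ solves
\[v_{rr}+\frac{6+2\gamma_i}rv_r+\Delta_yv=0,\qquad|v_i|\leq Cr^{-5/2-\gamma_i}.\]
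So $v_i$ is a harmonic function on a ball in $\R^{7+2\gamma_i}\times\R^k$, radial in the first factor, away from $\{r=0\}$. As $5/2+\gamma_i<5+2\gamma_i$, the singularity is removable. Thus $v_i$ is analytic and even in $r$, and each of its derivatives is bounded on $\B_3$. By the equation, each homogeneous Taylor term of $v_i$ at a point of the spine is determined by its restriction to $\{r=0\}$. We call $\hat u=v_0(0,\cdot)$ the \textbf{trace} of $u$.

The remainder satisfies
\begin{equation}\label{eq:perp}
|u^\perp|\leq Cr^{4/3}\quad\text{on }\C\cap\B_3.
\end{equation}
To see this, let $U(r,y)\leq Cr^{-5/2}$ be the $L^2$ norm of $u^\perp(r\,\cdot,y)$ on the link. Where $U>0$ we have $\mathcal LU\geq0$, with $\mathcal L=\partial_r^2+6r^{-1}\partial_r+\Delta_y-9r^{-2}$. Note that $\mathcal Lr^a=(a^2+5a-9)r^{a-2}$ is negative for $a=-3$, $-5/2$ and $4/3$. By Young's inequality, the function
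\[b=r^{-5/2}|y-y_0|^{23/6}+C_2r^{4/3}\]
therefore satisfies $\mathcal Lb\leq0$ when $C_2$ is large. For $|y_0|\leq7/2$, the maximum principle on $\{r>0,\ r^2+|y-y_0|^2<1/16\}$ gives $U\leq Cb+\eta r^{-3}$ for every $\eta>0$. Hence $U(r,y_0)\leq Cr^{4/3}$, and interior estimates at scale $r$ give \eqref{eq:perp}.

\begin{lemma}\label{lem:jacobi}
Let $u$ be a Jacobi field on $\C\cap\B_4$ with $|u|\leq r^{-5/2}$, and let $y_0$ be a point of the spine with $|y_0|\leq1$.
\begin{enumerate}
\item If $u$ is a Jacobi field on all of $\C$ and $|u|\leq C's^3r^{-5/2}$ on $\B_s$ for all $s>0$, then $u=0$.
\item Suppose that $\xi\in\R^8$ and $\sup_{\B_s(y_0)}r^3|u-\xi\cdot\nu|=O(s^{7/2})$ as $s\to0$. Then $\hat u$, $\nabla\hat u$ and $\nabla^2\hat u$ vanish at $y_0$. Moreover, there is a Killing field $X$ with $X(0,y_0)=\xi$ such that
\[r^3|u-X\cdot\nu|\leq Cs^4\big(|\nabla^3\hat u(y_0)|+s^{1/3}\big)\quad\text{on }\B_s(y_0),\text{ for all }s\leq1.\]
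\item If $u\geq0$, then $\sup_{\B_2}r^2u+|\nabla^2\hat u(y_0)|\leq C\hat u(y_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, apply the estimates above to $s^{-1/2}u(s\,\cdot)$. They give $|u^\perp|\leq Cs^{-5/6}r^{4/3}$ on $\B_{3s}$, and $|\nabla^lv_i(0)|\leq C_ls^{1/2-\gamma_i-l}$, for all $s>0$. None of the exponents of $s$ is zero, so $u^\perp$ and all the $v_i$ vanish.

For part 2, project the hypothesis onto each $\varphi_i$. This shows that the Taylor terms of $v_0$ at $(0,y_0)$ of degree at most two vanish, and that $\sum_{\gamma_i=0}v_i(0,y_0)\varphi_i=\xi\cdot\nu$. The linear terms of the $v_i$ with $\gamma_i=0$ depend only on $y-y_0$. They contribute the normal component of a rotation about $(0,y_0)$ which mixes the $y$ and $z$ variables. The constant terms of the $v_i$ with $\gamma_i=1$ contribute the normal component of a rotation of $\R^8$. Let $X$ be the sum of $\xi$ and these two rotations. By Taylor's theorem and \eqref{eq:perp}, on $\B_s(y_0)$ we have
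\[|u-X\cdot\nu|\leq C\Big(r^{-2}\big(|\nabla^3\hat u(y_0)|s^3+s^4\big)+s^2+r^{4/3}\Big),\]
which gives the estimate.

For part 3, $v_0$ is a nonnegative harmonic function. So $v_0$ and its second derivatives are bounded on $\B_2$ by $Cv_0(0,y_0)$. The Harnack inequality on $\C$ at scale $r$ bounds $u$ by a multiple of its average over the link, which is $r^{-2}v_0$.
\end{proof}

\end{document}
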